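# Christodoulou's naked singularities are critical: instability under smooth perturbations and codimension-one stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spherically symmetric dynamics near Christodoulou's $k$-self-similar naked singularities for small $k$, at the regularity of the background. The singularity persists exactly on a Lipschitz hypersurface of initial data. On one side a black hole forms. On the other side the singularity disappears, and for a class of exteriors the solution disperses. Arbitrarily small smooth perturbations reach both sides. This disproves the nonlinear stability theorem of [W. Zheng, arXiv:2605.16235] and replaces it by a codimension-one statement in a weaker topology. By an independent argument, we find a growing mode for every $0<k^2<1/3$.

## 1 Introduction

Weak cosmic censorship predicts that generic gravitational collapse produces no singularity visible from infinity. Its best understood test case is the spherically symmetric Einstein-scalar field system
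$$Ric_{\mu\nu}=2\partial_\mu\phi\,\partial_\nu\phi,\qquad \Box_g\phi=0. \tag{1.1}$$
For $0<k^2<1/3$, Christodoulou [6] constructed $k$-self-similar naked singularity solutions of (1.1). Their data $\phi_k$ are posed on an outgoing null cone. They are smooth except on the past light cone of the singularity $\mathcal O$, where they are $C^{1,\alpha}$ with
$$\alpha=\frac{k^2}{1-k^2}.$$
He also proved that naked singularities are unstable under perturbations of bounded variation [7].

Those perturbations are rougher than $\phi_k$. Zheng [20], relying on the linear analysis of Singh–Zheng [19], states that for small $k$ every small perturbation as regular as $\phi_k$ leads again to a naked singularity. We show that this statement misses one unstable direction, and we describe the dynamics on both sides of it.

**Theorem 1.1** (Informal statement of Theorems 3.1 and 3.2). *Let $0<k\ll1$. A neighborhood of $\phi_k$ in a weighted $C^2$ topology is divided in two by a Lipschitz hypersurface $\Sigma$ through $\phi_k$.*

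- *Data on $\Sigma$ form a naked singularity close to the self-similar one.*
- *Data on one side form a black hole.*
- *Data on the other side form no singularity at $\mathcal O$. For a suitable choice among Christodoulou's exteriors, they disperse.*

*The family $p\phi_k$ crosses $\Sigma$ at $p=1$. For a fixed $\psi\in C_c^\infty$, the family $\phi_k+\tau\psi$ crosses it at $\tau=0$.*

The theorems also cover the explicit family
$$\partial_r(r\phi)=-p\,k^{-1}|r-1|^{\alpha}\quad(0\le r\le2),\qquad 0<p\le\tfrac1{2k}, \tag{1.2}$$
levelled off to a constant on $2\le r\le3$. It has a single critical value $p_*=1+O(k^2)$. The solution disperses for $p<p_*$, forms a naked singularity for $p=p_*$, and forms a black hole for $p>p_*$.

**Theorem 1.2** (Informal statement of Theorem 3.3). *For every $0<k^2<1/3$, the linearized equations on the $k$-self-similar interior have a growing mode of class $C^{1,\alpha}$.*

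**Comparison with the stability theorem of [20].** Our reduced equations are those of [20]. The perturbations $(p-1)\phi_k$ and $\tau\psi$ belong to the localized Hölder spaces used there and can be arbitrarily small. Theorem 1.1 therefore contradicts Theorem 3.1 of [20], and removes the resulting counterexample to weak cosmic censorship. Theorem 1.2 shows that the instability is already linear. We have not traced the discrepancy to a particular step of [19], and we use no result of [19, 20].

**The instability mechanism.** Let $\varepsilon$ be the squared amplitude of the cusp of $\partial_r(r\phi)$, measured in self-similar variables, and let $t$ be logarithmic time. Zooming in on the cusp reduces its amplitude at rate $\alpha$. The blue-shift raises it at a rate proportional to the mass ratio, which is itself proportional to $\varepsilon$. We derive the exact equation
$$\frac{d\varepsilon}{dt}=2\varepsilon\,(Q\varepsilon-\alpha),$$
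in which $Q$ is comparable to $1$ and depends only weakly on the history of $\varepsilon$. Christodoulou's solution is the equilibrium $\varepsilon=\alpha/Q$, and this equilibrium repels.

**Previous (in)stability results.** Liu–Li [14] gave a constructive version of the instability in [7]. Li [12] proved instability in all Hölder classes below $C^{1,\alpha}$, and recorded the existence of dispersive perturbations as open. For perturbations outside spherical symmetry, see [1, 13]. Singh [17, 18] proved stability under sufficiently regular exterior perturbations, and for test fields in the interior. Neither setting allows the interior blue-shift to change, so those results are consistent with ours.

**Relation to critical collapse.** Numerical work since Choptuik [2] places naked singularities on the threshold between dispersion and black hole formation; see [10]. Kehle–Unger [11] constructed thresholds occupied by extremal black holes. The closest result to ours is due to Cicortas–Rodnianski [8]. In $2+1$ dimensions with negative cosmological constant, they construct curves of $C^3$ data that cross the collapse threshold at a locally naked singularity. They propose a codimension-one threshold as a next step, and note that Christodoulou's examples are not believed to be critical. To our knowledge, Theorem 1.1 gives the first rigorous threshold of naked singularities in $3+1$ dimensions. Our data have finite regularity, and we make no claim about Choptuik's smooth critical solution.

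**Methodology and the role of small $k$.** We use Christodoulou's variables [3], the gauge of [17, 18] with $u$ reparametrized, and the classical Lyapunov–Perron method. The division of the exterior into regions follows [16, 17]. The global existence argument is in the spirit of [15]. Smallness of $k$ makes the amplitude evolve slowly compared with the shape of the profile.

**Some related open problems.** When $k$ is not small, we prove only linear instability. For a general exterior, we prove that subcritical solutions are regular near $\mathcal O$, but not that they disperse.

## 2 Preliminary

We take $k>0$ and write $q=1-k^2$. Unless stated otherwise, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ are independent of $k$.

### 2.1 The equations in spherical symmetry

Write the metric as $-\Omega^2du\,dv+r^2d\sigma^2$. The initial cone is $\{u=-1\}$ and the center is $\{u=v\}$. Put $\lambda=\partial_vr$, $\nu=\partial_ur$ and $\mu=2m/r=1+4\lambda\nu/\Omega^2$. Where $\lambda>0>\nu$, set $\partial_r=\lambda^{-1}\partial_v$ and
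$$\kappa=\frac1{1-\mu},\quad h=\partial_r(r\phi),\quad \theta=h-\phi=r\partial_r\phi,\quad \zeta=\frac{r\partial_u\phi}{\nu},\quad b=\frac{(\kappa-1)|\nu|}{r}.$$
The equations are
$$\partial_r(r\theta)=r\partial_rh,\quad \partial_r(r\mu)=(1-\mu)\theta^2,\quad r\partial_r\log|\nu|=\kappa-1,\quad r\partial_r(\nu\zeta)=-\nu\theta, \tag{2.1}$$
$$\partial_u\log\lambda=-b,\qquad \partial_uh=b\theta,\qquad \partial_u(r\mu)=(1-\mu)\zeta^2\nu. \tag{2.2}$$
They imply
$$r\partial_rb=\frac{\kappa\theta^2|\nu|}{r}-2b,\qquad \partial_u(\lambda\partial_vh)=\lambda\theta\Big(\partial_vb-\frac{b\lambda}{r}\Big). \tag{2.3}$$
The free datum is the function $h(r)$ on the initial cone, modulo constants. We label the ingoing cone through the initial sphere $r=1$ by $v=0$, and write $\mathcal O=(0,0)$.

### 2.2 Known results on the initial value problem

**(F1) Well-posedness** [3, 5, 9]. Each $h\in BV$ has a unique maximal development, in which $\mu\to0$ at regular points of the center. If $h\in C^1[0,r_1)$, the solution is $C^1$ in the corresponding domain of dependence. There (1.1) is equivalent to $\partial_uh=b\theta$, with the geometry determined by (2.1) and a regular center. A $C^1$ solution continues while $\log\lambda$, $\partial_v\log\lambda$ and $\partial_vh$ stay bounded. Away from the center, an untrapped solution continues while $r$ is bounded below, and continuity and $C^1$ regularity of $h$ propagate along ingoing cones.

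**(F2) Small variation** [5]. If the total variation of $h$ on an outgoing cone is below an absolute constant, its development is global, untrapped, and regular at the center.

**(F3) Trapped surfaces** [4]. There are absolute constants $c_0,c_1>0$ with the following property. Take two spheres on an untrapped outgoing cone, with radii $r_1<r_2$ and masses $m_1,m_2$, and let $d=r_2/r_1-1$. If $d\le c_0$ and $2(m_2-m_1)/r_2>c_1d\log(1/d)$, then a trapped surface forms. The development then has a black hole and a complete future null infinity [9].

### 2.3 Christodoulou's naked singularity spacetime

Define
$$s=-\log r(u,0),\quad x=\log\frac{r}{r(u,0)},\quad \beta=\frac{\nu/r}{(\nu/r)(u,0)},\quad \xi=\beta\zeta.$$
Along ingoing rays, $dx/ds=1-\beta$. Hence $\theta=\partial_x\phi$ and $\xi=(\beta-1)\theta-\partial_s\phi$. Equations (2.1)–(2.2) become
$$\partial_x\kappa=\kappa(1+\theta^2-\kappa),\qquad \partial_x\beta=(\kappa-2)\beta,\qquad \partial_x\xi=-\xi-\beta\theta, \tag{2.4}$$
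$$\partial_s\theta+(1-\beta)\partial_x\theta=\beta(\kappa-1)\theta+\xi, \tag{2.5}$$
$$\partial_s\log\kappa=\kappa-1-(\partial_s\phi)^2+(1-a)(\theta+\partial_s\phi)^2,\qquad a:=1/\beta. \tag{2.6}$$

A solution is $k$-self-similar if $\partial_s\phi=k$ and $\kappa,\beta$ depend only on $x$. In that case
$$a'=a(2-\kappa),\qquad (1-a)\theta'=a(\theta+k)-\kappa\theta,\qquad \kappa=1+k^2-(1-a)(\theta+k)^2. \tag{2.7}$$
We recall the following facts from [6, 17], with constants depending on $k$.

The point $(a,\theta)=(0,0)$ is a saddle with eigenvalues $\pm1$. The interior solution is the unique orbit leaving it with $a>0$. It is analytic in $e^x$ near the center and has $\theta>0$. It reaches $a=1$ at $x=0$, where $\theta=1/k$ and $\kappa=1+k^2$. This endpoint is a node, and for small $\pm x>0$,
$$\theta=k^{-1}+c_\pm|x|^\alpha+O(|x|),\qquad x\theta'=\alpha c_\pm|x|^\alpha+O(|x|). \tag{2.8}$$
Here $c_-\ne0$, and every $c_+\in\mathbb R$ gives a local continuation. The naked singularity exteriors are continuations that exist for all $x>0$, with $\beta<1$ and
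$$(\theta,\kappa,\beta,\xi)\to(-k,1+k^2,0,0)\qquad\text{as }x\to\infty. \tag{2.9}$$

For such an exterior, $r\partial_rh=\theta+\theta'\to-k$. For small $k$, choose $x_1$ so that
$$|\theta|,\ |r\partial_rh|\le\tfrac18,\qquad \kappa\le\tfrac98,\qquad \beta,\ |\xi|\le\tfrac1{200}\qquad (x\ge x_1).$$
We make the data asymptotically flat by multiplying $\partial_rh$ by a compactly supported cutoff, with values in $[0,1]$ and equal to $1$ for $x\le x_1$. By (2.1), this preserves $|\theta|\le1/8$ for $x\ge x_1$. We write $\phi_k$ for any datum obtained in this way, and $h_k$ for its $h$.

### 2.4 Function spaces

Let $\mathcal X$ consist of the data for which $h$ is continuous, is $C^1$ away from $r=1$, and satisfies
$$\|\phi\|:=\sup_{r\le2}|r-1|^{1-\alpha}|h'(r)|+\sup_{r\ge2}r^2|h'(r)|<\infty.$$
On bounded intervals this norm is weaker than the norms of [20], which involve at least six derivatives. Proposition 4.3 will show that $h_k'=k(1-r)^{\alpha-1}(1+O(k^2))$ on $[0,1)$. Thus
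$$\mathcal D=\{\phi\in\mathcal X:\ \tfrac12<\inf\omega\le\sup\omega<2\},\qquad \omega:=h'/h_k'\ \text{ on }[0,1),$$
is an open neighborhood of $\phi_k$.

We call a datum *$\delta$-balanced* if
$$|h(1+\varrho)-h(1-\varrho)|\le\delta\varrho^\alpha\quad(0<\varrho\le1),\qquad |\varrho\,h'(1+\varrho)|\le\delta\min\{\varrho,1\}^\alpha\quad(\varrho>0). \tag{2.10}$$
The datum (1.2) with $p=1$ is $O(k)$-balanced and has $\omega=1+O(k^2)$.

Finally, fix $\psi\in C_c^\infty(0,\infty)$, independent of $k$. We require that $(r\psi)''$ is nonnegative and not identically zero on $[0,1]$, and that it vanishes near $r=1$.

## 3 Main results and outline of the proof

**Theorem 3.1.** *Let $k>0$ be sufficiently small. There is a Lipschitz function $p_*:\mathcal D\to(0,\frac1{2k})$, depending only on $\omega$, with $|p_*-1|\lesssim\sup|\omega-1|$. In particular $p_*(\phi_k)=1$. For $\phi\in\mathcal D$ and $0<p\le\frac1{2k}$, the development of $p\phi$ has the following properties.*

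*(a) If $p<p_*$, then $\sup_{u\le v\le0}\mu\to0$ as $u\to0$, and $\mathcal O$ is a regular point of the center.*

*(b) If $p>p_*$, there is a trapped surface, and future null infinity is complete.*

*(c) If $p=p_*$, the region $\{u<0,\ v\le0\}$ is untrapped and $\mu(u,0)\approx k^2$, so $\mathcal O$ is singular. Suppose that $|\omega(r)-\omega_1|\le B(1-r)^\eta$, where $\omega_1\in[\frac12,2]$ and $0\le\eta\le\frac18$. Then in this region, in the gauge of Section 4.4, the functions $\theta,\zeta,\mu$ and $r/r(u,0)$ differ from their $k$-self-similar values by at most $C_kB|u|^\eta$.*

*(d) If $p=p_*$ and $\|\phi-\phi_k\|$ is small enough in terms of $\phi_k$, there is no trapped surface, and future null infinity is incomplete.*

*(e) If $\tau>0$ and $\phi+\tau\psi\in\mathcal D$, then $p_*(\phi)-p_*(\phi+\tau\psi)\gtrsim k\tau$. Hence $\Sigma=\{p_*=1\}$ is locally a Lipschitz graph over a closed complement of $\psi$.*

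Parts (a), (b), (c) and (e) do not depend on the choice or truncation of the exterior.

**Theorem 3.2.** *There is an absolute constant $\delta_*>0$ such that the following holds for small $k$. Let $\phi\in\mathcal D$ be $\delta_*$-balanced.*

*(a) If $p=p_*$, the conclusions of Theorem 3.1(d) hold.*

*(b) If $p<p_*$, the solution disperses: it is untrapped and regular at the center on all of $\{-1\le u\le v<\infty\}$, future null infinity is complete, and $\sup_v(|\theta|+\mu)\to0$ as $u\to\infty$.*

*Moreover, the choice $c_+=c_-$ in (2.8) gives a naked singularity datum $\phi_k$ with a neighborhood in $\mathcal X$ consisting of $\delta_*$-balanced data.*

**Theorem 3.3.** *Let $0<k^2<1/3$. For some $\sigma\in(k^2,2-k^2]$, the linearization of (2.4)–(2.6) about the $k$-self-similar interior has a solution*
$$(\delta\phi,\ \delta\log\kappa,\ \delta\log a)=e^{\sigma s}(f,K,L)(x),\qquad x\le0,$$
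*with $L(0)=0$ and $K(0)>0$. It is analytic in $e^x$ at the center, where $K$ vanishes. The function $|x|^{1-\alpha}f''$ is bounded near $x=0$. The mode is not pure gauge.*

**Outline of the proof.** In Section 4 we split the interior solution into a shape and an amplitude. We solve for the shape in terms of the amplitude, which leaves a scalar equation with exactly one bounded solution. All other solutions leave it monotonically, until (F2) or (F3) applies. Section 5 treats the exterior. Section 6 proves Theorem 3.3 and is independent of Sections 4 and 5.

## 4 Dynamics in the interior region

### 4.1 Set-up

On $\{-1\le u\le v<0\}$, put $t=-\log|u|$ and $y=\log(u/v)\in[0,\infty)$. Then $D:=|u|\partial_u=\partial_t-\partial_y$. Define
$$w=\partial_yh,\quad A=-\partial_y\log\lambda,\quad \rho=\frac{r}{|u|\lambda(u,u)},\quad \bar g=\frac{|\nu|}{\lambda(u,u)},\quad g=\kappa\bar g,\quad G=|u|b=\frac{g-\bar g}{\rho}.$$
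At the center, $|\nu|=\lambda$. Integrating (2.1) from there gives
$$\begin{gathered}
\rho=\int_0^ye^{-y'-\int_0^{y'}A}dy',\qquad \theta=\frac1\rho\int_0^y\rho w,\qquad g=\exp\int_0^y\theta^2\frac{\rho_y}{\rho},\\
\bar g=\frac1\rho\int_0^yg\rho_y,\qquad G=\frac1{\rho^2}\int_0^yg\theta^2\rho_y,\qquad \zeta=-\frac1{\bar g}\int_0^y\bar g\theta\frac{\rho_y}{\rho}.
\end{gathered}\tag{4.1}$$
By (2.2), $D\log\lambda=-G$ and $Dh=G\theta$. Differentiating in $y$ gives the closed system
$$Dw=Gw+\theta\Big(G_y-G\frac{\rho_y}{\rho}\Big),\qquad DA=G_y. \tag{4.2}$$

Conversely, a continuous solution of (4.2), understood along characteristics, gives a solution of (1.1). Define $\lambda$ and $h$ by integrating $D\log\lambda=-G$ and $Dh=G\theta$ from the initial cone. Then (4.2) shows that $\partial_yh=w$ and $\partial_y\log\lambda=-A$. Set $r=\int_u^v\lambda$ and $r\phi=\int_u^v\lambda h$. Since $\bar g_y=G\rho_y$, we obtain $\partial_ur=-\lambda(u,u)\bar g$, and (F1) applies.

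Now write
$$w=\sqrt\varepsilon\,e^{-\alpha y}V,\qquad \varepsilon=\frac{\alpha}{Z(t)},\qquad \theta=\sqrt\varepsilon\,\Theta,\qquad G=\varepsilon\mathcal G,\qquad U=(V,A).$$
Through (4.1), $\Theta$ and $\mathcal G$ are functionals of $(U,\varepsilon)$, and $\varepsilon$ enters only through $g=\exp(\varepsilon\int\Theta^2\rho_y/\rho)$. Define
$$Q[U,\varepsilon]=\mathcal G(\infty),\qquad R[U,\varepsilon]=\Big((\mathcal G-Q)V+e^{\alpha y}\Theta\big(\mathcal G_y-\mathcal G\tfrac{\rho_y}{\rho}\big),\ \ \mathcal G_y\Big).$$
We have
$$Dw=\sqrt\varepsilon\,e^{-\alpha y}\Big(DV+\big(\tfrac{\varepsilon'}{2\varepsilon}+\alpha\big)V\Big).$$
We fix the splitting of $w$ by requiring $\frac{\varepsilon'}{2\varepsilon}+\alpha=\varepsilon Q$. Then (4.2) becomes
$$Z'=2\alpha\big(Z-Q[U,\varepsilon]\big),\qquad DU=\varepsilon R[U,\varepsilon]. \tag{4.3}$$
Since $\partial_t\log\lambda(u,0)=-\varepsilon Q$, we also have
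$$\frac{\lambda(u,0)}{\lambda(-1,0)}=|u|^\alpha\Big(\frac{Z(t)}{Z(0)}\Big)^{1/2}. \tag{4.4}$$

### 4.2 Estimates on a single cone

For continuous $U=(V,A)$, set
$$\|U\|_-=\sup_ye^{-y/8}|V|+\int_0^\infty|A|,\qquad \|U\|_+=\sup_ye^{y/2}(|V|+|A|).$$
Call $(U,\varepsilon)$ *admissible* if $\frac14\le V\le4$, $\int|A|\le\frac12$ and $0\le\varepsilon\le1$. Assume $\alpha\le1/8$.

**Lemma 4.1.** *On the admissible set, $Q$ and $R$ are bounded, together with their first two derivatives in $(U,\varepsilon)$. Here $U$ is measured in $\|\cdot\|_-$ and $R$ in $\|\cdot\|_+$. Moreover, for an absolute constant $C_0$,*
$$C_0^{-1}\le Q\le C_0,\qquad \kappa\lesssim1,\qquad \sup_y\mu\lesssim\varepsilon,\qquad \mu|_{y=\infty}\approx\varepsilon.$$

*Proof.* Allow complex arguments with $\sup e^{-y/8}|V|<5$, $\int|A|<1$ and $|\varepsilon|<2$. Let $\rho_0=1-e^{-y}$. Since $\operatorname{Re}e^{-\int A}\ge e^{-1}\cos1$, we have $|\rho|\approx\rho_0$ and $|\rho_y|\approx e^{-y}$. We use (4.1) and the identity
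$$\mathcal G_y=\frac{\rho_y}{\rho}\Big(\frac{g\Theta^2}{\rho}-2\mathcal G\Big)$$
to obtain, in turn,
$$|\Theta|\lesssim\rho_0e^{y/8},\qquad |g|\lesssim1,\qquad |\mathcal G|\lesssim\rho_0,\qquad |\mathcal G_y|+|\mathcal G\rho_y/\rho|+|\mathcal G-Q|\lesssim e^{-3y/4}. \tag{4.5}$$
Thus $|Q|+\|R\|_+\lesssim1$. These expressions are holomorphic in $(U,\varepsilon)$, so Cauchy's estimates bound their derivatives on the admissible set.

For admissible arguments, $g\ge\bar g\ge1$, and $\Theta\gtrsim1$ for $y\ge1$. This gives $Q\gtrsim1$. The remaining claims follow from $\kappa-1=\varepsilon\rho\mathcal G/\bar g$. ∎

**Lemma 4.2.** *There is an absolute constant $0<Z_1<\min\{C_0^{-1},\frac15\}$ such that, for small $\alpha$, any cone carrying admissible data with $\varepsilon\ge\alpha/Z_1$ develops a trapped surface.*

*Proof.* Use the spheres $y=1/\alpha$ and $y=1/\alpha+1$. Then $d\approx e^{-1/\alpha}$, so $d\le c_0$ and $\log(1/d)\le2/\alpha$. Between these spheres, (4.1) gives $\Theta\gtrsim1/\alpha$. Since $1-\mu\gtrsim1$, (2.1) yields
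$$\frac{2(m_2-m_1)}{r_2}\gtrsim\frac{\varepsilon d}{\alpha^2}\ge\frac{d}{Z_1\alpha}\ge\frac{d\log(1/d)}{2Z_1}.$$
The implicit constant is independent of $Z_1$. Hence (F3) applies when $Z_1$ is small. ∎

We fix $Z_1$ and only then take $k$ small.

### 4.3 The self-similar solution

**Proposition 4.3.** *The $k$-self-similar interior is a stationary solution $(\mathring U,\mathring Z)$ of (4.3), with $\mathring U=(\mathring V,\mathring A)$ and*
$$\|\mathring U-(1,0)\|_++|\mathring Z-1|\lesssim\alpha.$$
*On its initial cone, $1-r=e^{-y}(1+O(\alpha))$ and $h_k'=k(1-r)^{\alpha-1}(1+O(\alpha))$.*

*Proof.* On the set $\|U-(1,0)\|_+\le\frac1{12}$, $0\le\varepsilon\le C_0\alpha$, consider the map
$$(U,\varepsilon)\mapsto\Big((1,0)+\hat\varepsilon\int_y^\infty R[U,\varepsilon],\ \ \hat\varepsilon\Big),\qquad \hat\varepsilon=\frac{\alpha}{Q[U,\varepsilon]}.$$
By Lemma 4.1, it preserves this set and has Lipschitz constant $O(\alpha)$. Its fixed point is a stationary solution, with $\|\mathring U-(1,0)\|_+\lesssim\alpha$ and $\mathring Z=Q$. Replacing $(e^{-\alpha y}\mathring V,\mathring A,\varepsilon)$ by $(1,0,0)$ changes $Q$ by $O(\alpha)$, and produces
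$$\int_0^1\Big(1+\frac{\log(1-\rho)}{\rho}\Big)^2d\rho=1-\frac{\pi^2}3+\frac{\pi^2}3=1.$$

For this solution, (4.4) gives $\lambda(u,0)\propto|u|^\alpha$ and $r(u,0)=|u|^{1+\alpha}$. The functions $\theta,\kappa,\beta$ depend only on $x$. At the center $\partial_t\phi=w(0)$, so $\partial_s\phi$ is a positive constant $k'$.

At $x=0$, (2.2) gives $\kappa-1=-\partial_s\log\lambda=\alpha/(1+\alpha)=k^2$, while (2.6) gives $\kappa-1=k'^2$. Thus $k'=k$. The solution is therefore the unique orbit of (2.7) leaving the saddle. The last two formulas follow from (4.1) and $h'=w/\partial_yr$. ∎

### 4.4 Reduction to a scalar equation

For all data, choose $v$ so that $r(-1,v)$ agrees with the solution of Proposition 4.3 for $v\le0$. For $v\ge0$, take $\lambda(-1,v)=\lambda(-1,0)$. The datum $p\phi$, with $\phi\in\mathcal D$, then corresponds to
$$U_0=(V_0,\mathring A),\qquad V_0=\omega\mathring V\in[\tfrac13,3],\qquad Z(0)=\mathring Z/p^2. \tag{4.6}$$
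In particular, $p$ enters only through $Z(0)$.

Given any continuous $Z:[0,\infty)\to\mathbb R$, set $\varepsilon=\alpha/\max\{Z,Z_1\}$. Write $U(t,y)=U_0(t+y)+E(t,y)$. The second equation of (4.3) reads
$$E(t,y)=\int_0^t\varepsilon(t')\,R[U(t'),\varepsilon(t')](y+t-t')\,dt'. \tag{4.7}$$
Let $\Delta$ denote the difference of quantities computed from two inputs $(V_0,Z)$. Put
$$n(t)=\sup_ye^{-y/8}|\Delta V_0(t+y)|,\qquad \mathcal JF(t)=F(t)+\int_0^te^{-(t-t')/4}F(t')\,dt',$$
and let $Q_0(t)=Q[(V_0(t+\cdot),0),0]$.

**Proposition 4.4.** *Equation (4.7) has a unique continuous solution with $\sup_t\|E\|_+\le\frac1{12}$. It satisfies $\|E\|_+\lesssim\alpha$, and $(U(t),\varepsilon(t))$ is admissible for all $t$. With $\mathcal Q[Z](t):=Q[U(t),\varepsilon(t)]$, we have*
$$\|\Delta E(t)\|_++|\Delta\mathcal Q(t)-\Delta Q_0(t)|\lesssim\alpha\,\mathcal J(n+|\Delta Z|)(t),\qquad |\Delta Q_0(t)|\lesssim n(t). \tag{4.8}$$

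*Proof.* The bound $\|E\|_+\le\frac1{12}$ implies admissibility. Translation by $t-t'$ gains a factor $e^{-(t-t')/2}$ in $\|\cdot\|_+$, and $\varepsilon\lesssim\alpha$. By Lemma 4.1, the right side of (4.7) therefore has size and Lipschitz constant $O(\alpha)$, uniformly in $t$. The contraction principle gives the solution.

Since $|\Delta\varepsilon|\lesssim\alpha|\Delta Z|$, we also have
$$\|\Delta E(t)\|_+\lesssim\alpha\int_0^te^{-(t-t')/2}\big(\|\Delta E\|_++n+|\Delta Z|\big)\,dt'.$$
Grönwall's inequality for $e^{t/2}\|\Delta E\|_+$ gives the bound on $\Delta E$.

Finally, $\mathcal Q-Q_0$ is the increment of $Q$ from the point $((V_0(t+\cdot),0),0)$ along the vector $\mathbf e=(E+(0,\mathring A(t+\cdot)),\varepsilon)$. This vector has size $O(\alpha)$. Since two derivatives of $Q$ are bounded, the increments for the two inputs differ by $O(\alpha n+\|\Delta\mathbf e\|)$. This proves (4.8). ∎

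For fixed $V_0$, (4.8) implies
$$|\Delta\mathcal Q(t)|\le C_1\alpha\sup_{[0,t]}|\Delta Z|. \tag{4.9}$$
We assume $C_1\alpha\le\frac12$. The scalar equation
$$Z'=2\alpha\big(Z-\mathcal Q[Z]\big) \tag{4.10}$$
then has a unique global solution for each $Z(0)$. It describes the development of $p\phi$ for as long as $Z\ge Z_1$.

### 4.5 The threshold

**Proposition 4.5.** *For each $V_0$, equation (4.10) has exactly one bounded solution $Z_*$, and $C_0^{-1}\le Z_*\le C_0$. For any other solution, $J=Z-Z_*$ has constant sign and*
$$2\alpha(1-C_1\alpha)\le J'/J\le2\alpha(1+C_1\alpha). \tag{4.11}$$
*If two profiles $V_0$ satisfy $n(t)\le Be^{-\eta t}$ with $0\le\eta\le\frac18$, then $|\Delta Z_*(t)|\lesssim Be^{-\eta t}$.*

*Proof.* The bounded solutions are the fixed points of
$$\mathcal T[Z](t)=2\alpha\int_t^\infty e^{-2\alpha(t'-t)}\mathcal Q[Z](t')\,dt'. \tag{4.12}$$
By (4.9), $\mathcal T$ is a contraction in the supremum norm. Its values lie in $[C_0^{-1},C_0]$.

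For another solution, $J(0)\ne0$, and (4.9) gives
$$|J'-2\alpha J|\le2C_1\alpha^2\sup_{[0,t]}|J|.$$
Thus $|J|$ increases initially. While it increases, the supremum equals $|J(t)|$, so (4.11) holds. Hence $|J|'$ can never reach zero.

For the last claim, let $Z_*^{(2)}$ belong to the second profile. We have $\mathcal J(e^{-\eta t})\le9e^{-\eta t}$. By (4.8), the map $\mathcal T$ of the first profile therefore preserves the closed set $\{|Z-Z_*^{(2)}|\le CBe^{-\eta t}\}$, for a large absolute constant $C$. Its fixed point lies in this set. ∎

### 4.6 Proof concluded

Define
$$p_*=\big(\mathring Z/Z_*(0)\big)^{1/2}\approx1.$$
For $\phi_k$ we have $Z_*\equiv\mathring Z$, so $p_*=1$. Proposition 4.5 with $\eta=0$ gives $|\Delta p_*|\lesssim\sup|\Delta\omega|$. We now prove Theorem 3.1, apart from (d).

*Part (a).* If $p<p_*$, then $J(0)>0$. Thus $Z\ge Z_*>Z_1$ for all $t$, and $Z\to\infty$. Consequently
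$$\sup_y\mu\lesssim\varepsilon\to0,\qquad \int_0^\infty|w|\,dy\le4\sqrt\varepsilon/\alpha\to0.$$
Choose $u_1<0$ so that the variation of $h(u_1,\cdot)$ on $[u_1,0]$ is less than half the constant in (F2). By (F1), the solution extends slightly beyond $v=0$ for $u\le u_1$, and $h(u_1,\cdot)$ is continuous and of bounded variation. Its variation is therefore still below that constant on $[u_1,v_1]$, for some $v_1>0$.

Extend $h(u_1,\cdot)$ by a constant and apply (F2). By domain of dependence, our solution is regular on $\{u_1\le u\le v<v_1\}$. This region contains $\mathcal O$.

*Part (b).* If $p>p_*$, then $J(0)<0$, and the solution of (4.10) tends to $-\infty$. If $Z(0)>Z_1$, apply Lemma 4.2 at the first time when $Z=Z_1$. Otherwise apply it on the initial cone, where $p\le\frac1{2k}$ ensures $\alpha/Z(0)\le1$.

*Part (c).* Here $Z=Z_*$, so $\varepsilon\approx k^2$ for all $t$. Lemma 4.1 and (F1) give the first claim.

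The pair $((\omega_1\mathring V,\mathring A),\,\omega_1^2\mathring Z)$ is also a stationary solution of (4.3), and it represents the same self-similar $w$. Compare our solution with it. The hypothesis gives $|\Delta V_0(y)|\lesssim Be^{-\eta y}$, so Propositions 4.4 and 4.5 give
$$|\Delta Z_*|+\sup_y|\Delta V|+\int|\Delta A|\lesssim Be^{-\eta t}.$$
Insert this into (4.1). Since $e^{-\alpha y}$ is integrable, the stated estimates follow uniformly in $y$.

*Part (e).* Compare $\phi+\tau\psi$ with $\phi$, and put $\tau'=\tau/k$. By Proposition 4.3, the function $\Delta V_0=\tau\mathring V(r\psi)''/h_k'$ satisfies $0\le\Delta V_0\lesssim\tau'$. It is supported in a fixed bounded interval, and it is $\gtrsim\tau'$ on a fixed compact subinterval of $(0,\infty)$.

The kernel defining $\Theta$ in (4.1) is positive. Hence $\Delta Q_0\ge0$ for all $t$, and $\Delta Q_0\gtrsim\tau'$ on a fixed initial time interval. Also $\int_0^\infty\mathcal Jn\lesssim\tau'$. From (4.8) and (4.12) we first obtain
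$$\sup|\Delta Z_*|\lesssim\alpha\tau'+\alpha\sup|\Delta Z_*|,$$
so $\sup|\Delta Z_*|\lesssim\alpha\tau'$. Using (4.8) and (4.12) again gives
$$\Delta Z_*(0)\ge c\alpha\tau'-C\alpha^2\tau'\gtrsim k\tau.$$
This proves the inequality in (e). Since $p_*$ is Lipschitz, the graph property follows. ∎

## 5 The exterior region

In this section, a subscript $0$ on a dynamical variable denotes its value on $v=0$.

### 5.1 Incompleteness of future null infinity

**Lemma 5.1.** *Let $p=p_*$. Suppose that the development contains $\{u<0\}$, that $\kappa$ is bounded there, and that $\kappa\le5/4$ for all $x$ beyond some fixed value. Then future null infinity is incomplete.*

*Proof.* Since $\mathcal O$ is singular, the development is exactly $\{u<0\}$. The initial mass is finite and $\partial_um\le0$, so $\kappa-1\lesssim1/r$. Integrate $r\partial_r\log|\nu|=\kappa-1$, using this bound for $r\ge1$ and the hypotheses for $r\le1$. We find $|\nu|\lesssim e^{s/4}|\nu_0|$ for $v\ge0$.

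The vector $\partial_u$ is parallel along the initial cone. We have $\Omega^2=4\kappa\lambda|\nu|$, and $\lambda$ decreases in $u$. The ingoing geodesic with initial tangent $\partial_u$ therefore has affine length
$$\int_{-1}^0\frac{\Omega^2(u,v)}{\Omega^2(-1,v)}\,du\lesssim\int_0^\infty e^{s/4}e^{-s}\,ds.$$
The constants depend on the solution but not on $v$. This is incompleteness in the sense of [16, Definition 1.1]. ∎

### 5.2 Stability of the exterior on the threshold

We prove Theorem 3.1(d). In this subsection, constants may depend on $\phi_k$.

Let $B=\|\phi-\phi_k\|$. Then $p_*=1+O(B)$. By Theorem 3.1(c) with $\eta=0$, the values $\theta_0,\kappa_0,\xi_0$ lie within $O(B)$ of their background values. Since $Z=\mathring Z+O(B)$, (4.1) and (4.4) give
$$\int_0^s(\kappa_0-1)\,ds=\alpha t+O(B),\qquad s=(1+\alpha)t+O(B).$$
Hence, over every interval,
$$\int(\kappa_0-1-k^2)\,ds=O(B). \tag{5.1}$$

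Work on $\{s\le S,\ 0\le v\le v_{\max}\}$, where $S$ and $v_{\max}$ are arbitrary. Let $H(x)$ be the supremum of the deviation of $(\theta,\kappa,\beta,\xi)$ from the background, over all points of this region with coordinate at most $x$. Our bootstrap assumptions are that $H(x_1)$ is below a small constant and that $|\theta|\le\frac12$ for $x\ge x_1$.

*Step 1: the region $0\le x\le x_0\ll1$.* By (2.4), the deviations of $\kappa,\beta,\xi$ are $O(B+xH(x))$, and $1-\beta=(2-\kappa_0)x+O(x^2)$. Define
$$F_1=\frac{\big(\beta(\kappa-1)-(\kappa_0-1)\big)\theta+\xi-\xi_0}{1-\beta},\qquad F_2=\frac{2-\kappa_0}{1-\beta}-\frac1x.$$
The derivatives $\partial_x\kappa$, $\partial_x\xi$, $\partial_x\beta$ and $\partial_x^2\beta$ are polynomials in $(\theta,\kappa,\beta,\xi)$. Taylor's formula then shows that $F_1$ and $F_2$ are bounded, and that they deviate from the background by $O(H(x))$.

Put $\vartheta=\theta-\theta_0$. Parametrize an ingoing ray by $x$, starting at $x_{\rm in}$ on the initial cone. Equation (2.5) gives
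$$\vartheta(x)=I(x_{\rm in},x)\vartheta(x_{\rm in})+\int_{x_{\rm in}}^xI(x',x)F_1\,dx',\qquad I(x',x)=\exp\int_{s(x')}^{s(x)}(\kappa_0-1)\,ds.$$
We have $\kappa_0-1=\alpha(2-\kappa_0)+(1+\alpha)(\kappa_0-1-k^2)$. Thus (5.1) implies
$$I(x',x)=(x/x')^\alpha\exp\Big(\alpha\int_{x'}^xF_2+O(B)\Big).$$
Initially, $\vartheta=O(x^\alpha)$, and its deviation from the background is $O(Bx^\alpha)$. Subtract the background formula with the same $x_{\rm in}$. The deviation of $\vartheta$ is then $O(B+xH(x))$.

We conclude that $H(x)\lesssim B+xH(x)$. For a small fixed $x_0$, this gives $H(x_0)\lesssim B$.

*Step 2: the region $x_0\le x\le x_1$.* Choose the bootstrap constant so that $1-\beta$ is bounded below here. Each unknown then satisfies the same Lipschitz differential equation in $x$ as the background. This holds along outgoing cones for $\kappa,\beta,\xi$, and along ingoing rays for $\theta$. Thus $H(x)\lesssim B+\int_{x_0}^xH$, and so $H(x_1)\lesssim B$.

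*Step 3: the region $x\ge x_1$.* At $x=x_1$ we have $\kappa\le\frac54$ and $\beta,|\xi|\le10^{-2}$. Using $|\theta|\le\frac12$ in (2.4) gives
$$\kappa\le\tfrac54,\qquad \beta\le0.01\,e^{-3(x-x_1)/4},\qquad |\xi|\le0.03\,e^{-3(x-x_1)/4}.$$
Along ingoing rays, (2.5) now gives $|d\theta/dx|\le0.04\,e^{-3(x-x_1)/4}$. Every ray enters this region with $|\theta|\le\frac14$. Hence $|\theta|\le\frac13$.

For small $B$ the bootstrap closes. By (F1), the solution exists and is untrapped on $\{u<0\}$. Lemma 5.1 completes the proof. ∎

### 5.3 Balanced data and dispersion

We prove Theorem 3.2. Let $\phi$ be $\delta$-balanced with $k\le\delta\le\delta_*$, and let $p\le p_*$. Constants are again absolute.

We have $Z=Z_*+J$, where $Z_*\approx1$ and $J\ge0$ is nondecreasing. Section 4 therefore gives
$$r_0\approx|u|\lambda_0,\qquad |\nu_0|\approx\lambda_0,\qquad \mu_0\lesssim k^2,\qquad \frac{\lambda_0(u')}{\lambda_0(u)}\lesssim\Big|\frac{u'}{u}\Big|^\alpha\quad(u'\le u). \tag{5.2}$$

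*Step 1: the region $0<v\le-u$.* Put $z=|v/u|$ and $\ell=1+|\log z|$. Assume as a bootstrap that $|\theta|\le\delta^{3/4}\ell$ and $|\log(\lambda/\lambda_0)|\le1$. Then $dr/r\approx dz$ on outgoing cones. Equations (2.1) and (2.3) give
$$\mu+|u|b\lesssim\delta^{3/2},\qquad |\nu|\approx\lambda,\qquad u^2|\partial_vb|\lesssim\delta^{3/2}\ell^2.$$
On ingoing rays, $dz=v\,du/u^2$. Integrating (2.2)–(2.3) and using (5.2), we obtain
$$|v\partial_v\log\lambda|\lesssim\delta^{3/2}z\ell^2,\qquad |v\partial_vh|\lesssim\delta z^\alpha+\delta^{9/4}\int_0^z(z/z')^\alpha\ell(z')^3\,dz'\lesssim\delta z^\alpha. \tag{5.3}$$
The first bound improves the assumption on $\lambda$.

To estimate $\theta$, use the identity
$$\partial_u\big[\lambda_0(h-h_0)\big]=\lambda_0\big[(b-b_0)\theta-b_0(\phi-\phi_0)\big].$$
The bracket on the right is $O(\delta^2z^{1/2}/|u|)$ at both $(u,v)$ and $(u,-v)$. At the first point this follows from the bounds above, and at the second from (4.5). Initially, (2.10) gives $|h(-1,v)-h(-1,-v)|\lesssim\delta v^\alpha$. Integrating along both rays and subtracting gives
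$$|h(u,v)-h(u,-v)|\lesssim\delta z^\alpha. \tag{5.4}$$
By (4.1), $|h(u,-v)-\phi_0|\lesssim k\ell$. Hence $|h(u,v)-\phi_0|\lesssim\delta\ell$. Since $\phi-\phi_0=r^{-1}\int_{r_0}^r(h-\phi_0)\,dr$, we obtain $|\theta|\lesssim\delta\ell$. For small $\delta_*$, this closes the bootstrap.

*Step 2: the region $v\ge|u|$.* We allow $u\ge0$ when $p<p_*$. Assume as a bootstrap that $|v\partial_vh|\le\delta^{3/4}$ and $|v\partial_v\log\lambda|\le\frac14$. Put $\varsigma=(v-u)/v$.

Integrate (2.1) from $v=|u|$. The boundary values come from Step 1 if $u<0$, and from the regular center if $u\ge0$. We obtain, in turn,
$$r\approx\varsigma v\lambda,\qquad |\theta|\lesssim\delta^{3/4}\varsigma,\qquad \mu\lesssim\delta^{3/2}\varsigma^2,\qquad |\nu|\lesssim\lambda\,(v/|u|)^{1/2}.$$
By (2.3),
$$b+v|\partial_vb|+vb\lambda/r\lesssim\delta^{3/2}(v|u|)^{-1/2}. \tag{5.5}$$
The integral of the right side over $|u|\le v$ is $O(\delta^{3/2})$. Thus $\lambda$ changes by a bounded factor along each ingoing ray, and (2.2)–(2.3) give
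$$|v\partial_v\log\lambda|\lesssim\delta^{3/2},\qquad |v\partial_vh|\lesssim\delta. \tag{5.6}$$
This closes the bootstrap for $u<0$. Lemma 5.1 now proves Theorem 3.2(a).

*Step 3: dispersion.* Let $p<p_*$. By Theorem 3.1(a), Step 2 and (F1), the cone $u=0$ belongs to the development, and (5.6) holds on it.

To start the bootstrap at its vertex, cut off $\partial_vh$ and $\partial_v\log\lambda$ near $v=0$. The resulting data are $C^1$. By Step 2 and (F1), their solutions are global and satisfy (5.6) uniformly. Remove the cutoff along a subsequence. The variation of the approximating data near the vertex is uniformly small, so the limit is a BV solution by the estimates of [5]. Uniqueness identifies it with our solution.

For $v\ge1$ we have $\lambda\approx1$. Let $N_1$ be the supremum of $v^{3/2}|\partial_vh|$ over $1\le v\le v_{\max}$. The first equation of (2.1) gives $|\theta|\lesssim(1+N_1)v^{-1/2}$. Then (2.3) and (5.5) give
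$$N_1\le C_\phi+C\delta^{3/2}(1+N_1).$$
Thus $N_1$ is bounded independently of $v_{\max}$, and $\sup_v(|\theta|+\mu)\to0$ as $u\to\infty$.

Finally, $\Omega^2\gtrsim1$ for $u\ge1$, while $\Omega^2(-1,v)$ is bounded. The affine lengths of the ingoing rays therefore tend to infinity with $v$. This proves Theorem 3.2(b).

*Step 4: a balanced self-similar exterior.* Take $c_+=c_-$ in (2.8). By Proposition 4.3, $\alpha|c_-|=k(1+O(k^2))$, so (2.10) holds with $\delta=2k$ for small $\varrho$. Extend this local datum to an $O(k)$-balanced one. For example, interpolate to $h'(1+\varrho)=-h'(1-\varrho)$ and cut off beyond $\varrho=1$.

Apply Steps 1 and 2 with $p=p_*=1$ and $\delta=O(k)$. For some $v_0>0$, uniqueness shows that the solution on $\{v\le v_0\}$ is the self-similar continuation, for as long as that continuation exists. The estimates keep $\theta$ bounded and $\kappa\le\frac54$, so $\beta$ decreases and the continuation cannot break down. As $u\to0$, this region covers all $x>0$.

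By (2.4), $\beta$ and $\xi$ tend to zero as $x\to\infty$. Since $\xi=(\beta-1)\theta-k$, we obtain (2.9). The bounds (5.3), (5.4) and (5.6) are scale invariant, so the whole profile is $O(k)$-balanced. The truncation of Section 2.3 preserves this property.

A perturbation of norm $B$ changes the constant in (2.10) by $O(B/\alpha)$. This proves the last claim of Theorem 3.2. ∎

## 6 A growing mode for all $0<k^2<1/3$

We prove Theorem 3.3. In this section $a,\theta,\kappa$ denote the background, $T=\theta+k>0$, and constants depend on $k$.

### 6.1 Solutions regular at the singular horizon

Linearizing (2.4)–(2.6) gives
$$K'=2\theta f'-\kappa K,\qquad L'=-\kappa K, \tag{6.1}$$
$$(1-a)f''=(a\sigma+a-\kappa)f'+a\sigma f-\kappa\theta K+a(T+\theta')L, \tag{6.2}$$
$$(\sigma-\kappa)K+aT^2L+2k\sigma f=2(1-a)T(f'+\sigma f). \tag{6.3}$$
Under (2.4)–(2.5), the difference $\mathcal C$ of the two sides of (2.6) satisfies $\partial_x\mathcal C=-\kappa\mathcal C$. It is therefore enough to impose (6.3) at $x=0$.

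For $\sigma\in[k^2,2-k^2]$, prescribe
$$f'(0)=1,\qquad L(0)=0,\qquad K(0)=\frac{2k(\sigma-k^2)}{1+k^2+\sigma},\qquad f(0)=\frac{1+k^2-\sigma}{2k\sigma}K(0). \tag{6.4}$$
These values satisfy (6.3) at $x=0$, and they make the right side of (6.2) vanish there.

Write $f'=1+j$, and express $f,K,L$ in terms of $j$ by integration. Since $1-a=-qx+O(x^2)$, equation (6.2) takes the form
$$xj'+\frac{\sigma-k^2}{q}\,j=\mathcal F[j].$$
The map $\mathcal F$ is affine. By (2.8) and (6.4), $\mathcal F[0]=O(|x|^\alpha)$, and the linear part of $\mathcal F$ is bounded by $C|x|\sup_{[x,0]}|j|$. Hence
$$j(x)=\int_0^1\tau^{(\sigma-k^2)/q-1}\,\mathcal F[j](\tau x)\,d\tau$$
can be solved by contraction near $x=0$, in the norm $\sup|x|^{-\alpha}|j|$, uniformly in $\sigma$.

We obtain a solution of (6.1)–(6.4) that depends continuously on $\sigma$. The function $|x|^{1-\alpha}f''$ is bounded near $0$. By linearity, the solution extends to all $x<0$.

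### 6.2 A reflection symmetry

The triple $(f,K,L)=(T,\ \kappa'/\kappa,\ 2-\kappa-\sigma)$ solves (6.1)–(6.3). It is the pure gauge solution generated by relabelling $s$. To remove it, set
$$\chi=f/T,\qquad X=K-\chi\kappa'/\kappa,\qquad Y=L-\chi(2-\kappa-\sigma).$$
Write $M=aT^2$ and $N=(1-a)T^2$. By (2.4) and (2.7), $\kappa'/\kappa=2\theta T-M$. Equations (6.1) and (6.3) become
$$X'=M\chi'-\kappa X,\qquad Y'=(\kappa+\sigma-2)\chi'-\kappa X,\qquad 2N\chi'=(\sigma-\kappa)X+MY. \tag{6.5}$$

Let $x^*=\int_{-\infty}^xM/(2N)$ and $(\hat X,\hat Y)=e^{(1-\sigma)x^*}(X,Y)$. Then
$$\begin{aligned}
\hat X'&=\frac{M}{2N}\big[(1-\kappa)\hat X+M\hat Y\big]-\kappa\hat X,\\
\hat Y'&=\frac1{2N}\big[\big((\sigma-1)^2-(\kappa-1)^2\big)\hat X+(\kappa-1)M\hat Y\big]-\kappa\hat X.
\end{aligned}\tag{6.6}$$
This system has trace $-\kappa$, and it is unchanged under $\sigma\mapsto2-\sigma$.

Near the center, its coefficients are analytic in $e^x$, with limiting matrix $\left(\begin{smallmatrix}-1&0\\ *&0\end{smallmatrix}\right)$. Thus $e^x(\hat X,\hat Y)$ is bounded as $x\to-\infty$, and $(e^x\hat X)'=O(e^x)$, uniformly in $\sigma$. The limit
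$$\mathcal E(\sigma)=\lim_{x\to-\infty}e^x\hat X$$
therefore exists and is continuous in $\sigma$.

The Frobenius exponents in the variable $e^x$ are $-1$ and $0$. If $\mathcal E(\sigma)=0$, then $(\hat X,\hat Y)$ is analytic in $e^x$, and $\hat X$ vanishes at the center. By (6.5), the functions $f,K,L$ are then analytic in $e^x$, and $K$ vanishes at the center. It remains to find a zero of $\mathcal E$.

### 6.3 Proof concluded

As $x\to0^-$, we have $e^{-qx^*}\sim c|x|^{1/2}$ with $c>0$. Also $\kappa'(0)/\kappa(0)=k^{-2}-k^2>0$. We compare the two endpoints of the interval of $\sigma$.

- If $\sigma=k^2$, then $f(0)=K(0)=0$. Hence $X\sim T(0)\,x$ and $Y=O(|x|)$. It follows that $|x|^{-1/2}\hat X$ has a negative limit.
- If $\sigma=2-k^2$, then $\sigma>1+k^2$, so $K(0)>0$ and $f(0)<0$. Hence $X(0)>0$, and $Y$ is bounded. It follows that $|x|^{-1/2}\hat X$ has a positive limit.

In both cases $\hat Y=O(|x|^{1/2})$. The two pairs solve the same system (6.6). Their Wronskian satisfies $W'=-\kappa W$ and tends to zero at $x=0$, so it vanishes identically. The two solutions are therefore proportional, with a negative factor. Consequently
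$$\mathcal E(2-k^2)=-c'\,\mathcal E(k^2),\qquad c'>0.$$

Either $\mathcal E(2-k^2)=0$, or $\mathcal E$ changes sign on the interval. In both cases it has a zero $\sigma\in(k^2,2-k^2]$, and (6.4) gives $K(0)>0$. The gauge solution has $f'=\theta'$, which is unbounded at $x=0$ because $c_-\ne0$. Our mode has bounded $f'$ and is nonzero, so it is not pure gauge. ∎

## References

[1] X. An, Naked singularity censoring with anisotropic apparent horizon, arXiv:2401.02003.

[2] M. Choptuik, Universality and scaling in gravitational collapse of a massless scalar field, Phys. Rev. Lett. 70 (1993), 9–12.

[3] D. Christodoulou, The problem of a self-gravitating scalar field, Comm. Math. Phys. 105 (1986), 337–361.

[4] D. Christodoulou, The formation of black holes and singularities in spherically symmetric gravitational collapse, Comm. Pure Appl. Math. 44 (1991), 339–373.

[5] D. Christodoulou, Bounded variation solutions of the spherically symmetric Einstein-scalar field equations, Comm. Pure Appl. Math. 46 (1993), 1131–1220.

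[6] D. Christodoulou, Examples of naked singularity formation in the gravitational collapse of a scalar field, Ann. of Math. 140 (1994), 607–653.

[7] D. Christodoulou, The instability of naked singularities in the gravitational collapse of a scalar field, Ann. of Math. 149 (1999), 183–217.

[8] S. Cicortas and I. Rodnianski, On critical collapse in the (2+1)-dimensional Einstein-scalar field system, arXiv:2612.15843.

[9] M. Dafermos, Spherically symmetric spacetimes with a trapped surface, Class. Quantum Grav. 22 (2005), 2221–2232.

[10] C. Gundlach, D. Hilditch and J. M. Martín-García, Critical phenomena in gravitational collapse, arXiv:2507.07636.

[11] C. Kehle and R. Unger, Extremal black hole formation as a critical phenomenon, arXiv:2402.10190.

[12] J. Li, Interior instability of naked singularities of a scalar field, arXiv:2508.07655.

[13] J. Li and T. Li, Interior gravitational perturbations to naked singularities of a scalar field, arXiv:2609.15107.

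[14] J. Liu and J. Li, A robust proof of the instability of naked singularities of a scalar field in spherical symmetry, Comm. Math. Phys. 363 (2018), 561–578.

[15] J. Luk, S.-J. Oh and S. Yang, Solutions to the Einstein-scalar-field system in spherical symmetry with large bounded variation norms, arXiv:1605.03893.

[16] I. Rodnianski and Y. Shlapentokh-Rothman, Naked singularities for the Einstein vacuum equations: the exterior solution, arXiv:1912.08478.

[17] J. Singh, A construction of approximately self-similar naked singularities for the spherically symmetric Einstein-scalar field system, arXiv:2210.11325.

[18] J. Singh, High regularity waves on self-similar naked singularity interiors: decay and the role of blue-shift, arXiv:2402.00062.

[19] J. Singh and W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability, arXiv:2605.16095.

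[20] W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results, arXiv:2605.16235.
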